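\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal H}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bp}{\mathbf p}
\newcommand{\eps}{\varepsilon}

\title{The Exact Clique Density Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How few $r$-cliques can a graph with $n$ vertices and $m$ edges have? This question, the Erd\H os--Rademacher problem, was answered asymptotically by Razborov, Nikiforov and Reiher, and Kim, Liu, Pikhurko and Sharifzadeh described the extremal graphs up to $o(n^2)$ edges. We give the exact answer for all $r$, $n$ and $m$, which proves a conjecture of Lov\'asz and Simonovits from 1975. We also show that, whenever the minimum is positive, every minimiser of the number of $r$-cliques minimises the number of triangles. This determines all large extremal graphs of edge density bounded away from~$1$.
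\end{abstract}

\section{Introduction}

Write $K_r(G)$ for the number of $r$-cliques in a graph $G$, and $t_k(n)$ for the number of edges of the \emph{Tur\'an graph} $T_k(n)$, the complete $k$-partite graph of order $n$ whose parts are as equal as possible. An \emph{$(n,m)$-graph} has $n$ vertices and $m$ edges.

By Tur\'an's theorem~\cite{Tu}, an $(n,m)$-graph with $m>t_{r-1}(n)$ contains an $r$-clique. Following an unpublished result of Rademacher, Erd\H os~\cite{Er} asked how many it must contain. Thus the \emph{Erd\H os--Rademacher problem} is to find $G_r(n,m)$, the minimum of $K_r(G)$ over all $(n,m)$-graphs. Let $\cH$ be the family of complete partite graphs with a triangle-free graph inserted into one part, and let $H_r(n,m)$ be the same minimum taken over $\cH$ only.

\begin{conjecture}[Lov\'asz and Simonovits~\cite{LS76}]\label{cj:LS}
Let $r\ge3$. If $n$ is large enough in terms of $r$, then $G_r(n,m)=H_r(n,m)$ for all $0\le m\le\binom n2$.
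\end{conjecture}

Lov\'asz and Simonovits~\cite{LS83} proved this when $t_k(n)\le m\le t_k(n)+\eps n^2$, where $k$ is fixed, $\eps=\eps(k,r)>0$ is small and $n$ is large. Liu, Pikhurko and Staden~\cite{LPS} proved it when $r=3$, $m/\binom n2$ is bounded away from $1$ and $n$ is large. The value of $H_r(n,m)$ was computed in~\cite{LPS} for $r=3$ and by Liu and Pikhurko~\cite{LP} in general.

The asymptotic problem is well understood. After work of Bollob\'as~\cite{Bo} and Fisher~\cite{Fi}, the value of $G_r(n,m)$ was found up to $o(n^r)$ by Razborov~\cite{Ra} for $r=3$, by Nikiforov~\cite{Ni} for $r=4$ and by Reiher~\cite{Re} for all $r$. This is the \emph{clique density theorem}. Pikhurko and Razborov~\cite{PR}, for $r=3$, and Kim, Liu, Pikhurko and Sharifzadeh~\cite{KLPS}, for $r\ge4$, determined the almost extremal graphs up to $o(n^2)$ edges. Asymptotic results in which the number of smaller cliques is prescribed instead of the number of edges were obtained recently in~\cite{LLZ,MWZ}.

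\subsection{Main result}

Let $\sigma_s$ be the $s$-th elementary symmetric polynomial, with $\sigma_0=1$. Start with $T_k(n)$, $2\le k\le n$, and repeatedly move a vertex from the smallest part to a smallest other part, until $T_{k-1}(n)$ is reached. If the current part sizes are $a_1\ge\dots\ge a_k$, a move loses $a_{k-1}-a_k+1$ edges. Hence for $1\le m\le\binom n2$ there are unique integers $k\ge2$, $a_1\ge\dots\ge a_k\ge1$ and $d$ such that, with $\ba=(a_1,\dots,a_k)$,
\begin{equation}\label{eq:a}
n=\sigma_1(\ba),\qquad m=\sigma_2(\ba)-d,\qquad a_1\le a_{k-1}+1,\qquad 0\le d\le a_{k-1}-a_k .
\end{equation}
Here $t_{k-1}(n)<m\le t_k(n)$. Let $H^*(n,m)\in\cH$ be obtained from the complete partite graph with part sizes $\ba$ by deleting a $d$-edge star between the last two parts. For $r\ge3$ its number of $r$-cliques is
\[
h_r(n,m):=\sigma_r(a_1,\dots,a_k)-d\,\sigma_{r-2}(a_1,\dots,a_{k-2}).
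\]
We let $H^*(n,0)$ be the edgeless graph and put $h_r(n,m):=0$ for $m\le0$.

\begin{theorem}\label{th:main}
Let $r\ge3$. Every $(n,m)$-graph $G$ satisfies
\[
K_r(G)\ge h_r(n,m).
\]
If equality holds and $m>t_{r-1}(n)$, then also $K_3(G)=h_3(n,m)$.
\end{theorem}

Thus $G_r(n,m)=H_r(n,m)=h_r(n,m)$, and Conjecture~\ref{cj:LS} holds with no restriction on $n$.

The second assertion leads to an exact description of the extremal graphs, in terms of the following families from~\cite{LPS,LP}. Take the complete partite graph with parts $A_1,\dots,A_k$ of sizes $a_1,\dots,a_k$.
\begin{itemize}
\item A member of $\cH_1^*(n,m)$ is obtained by replacing the graph on $A_i\cup A_k$ with a triangle-free graph having $a_ia_k-d$ edges. Here $i=k-1$ if $d>0$, and $i<k$ is arbitrary if $d=0$.
\item The family $\cH_2^*(n,m)$ consists of the $k$-partite members of $\cH_1^*(n,m)$ and the graphs obtained as follows. Delete $d$ edges, each joining $A_k$ to some $A_i$ with $i<k$ and $|A_i|=|A_{k-1}|$, so that no vertex of $A_k$ loses edges to two different parts. If $d=0$ and $a_1\ge a_k+2$, one may instead use the part sizes $(a_2,\dots,a_{k-1},a_1-1,a_k+1)$ and delete $a_1-a_k-1$ edges by the same rule.
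\end{itemize}

\begin{corollary}\label{cor:structure}
For every $\eps>0$ there is $n_0$ such that, if $n\ge n_0$, $r\ge4$ and $t_{r-1}(n)<m\le\binom n2-\eps n^2$, then the $(n,m)$-graphs with the fewest $r$-cliques are precisely the members of $\cH_1^*(n,m)\cup\cH_2^*(n,m)$.
\end{corollary}

For extremal graphs in this range, the corollary removes the error of $o(n^2)$ edges from the description in~\cite{KLPS} and confirms~\cite[Conjecture~1.3]{LP}. We do not classify the extremal graphs when the edge density tends to $1$, although Theorem~\ref{th:main} reduces that task to the case $r=3$.

The proof of Theorem~\ref{th:main} is elementary and uses none of the asymptotic results above. Its starting point is easiest to see for triangles when $m\le n^2/3$. Let $\lambda$ be the largest real number such that some vertex set $Y$ spans at most $\lambda(|Y|-\lambda)$ edges, and add the other vertices to $Y$ one at a time. By the maximality of $\lambda$, a vertex that arrives with $j$ edges creates at least $\lambda(j-\lambda)$ triangles. So $K_3(G)\ge\lambda(m-\lambda(n-\lambda))$. The right-hand side counts the triangles in the join of an independent set of size $\lambda$ with a triangle-free graph, so for an exact result we need such a bound with an \emph{integer} $\lambda$. To get it, we symmetrise a counterexample in the manner of Zykov~\cite{Zy} and apply a maximum principle to two functions on its vertices. Larger cliques are then reduced to triangles by comparing the numbers of edges and of $(r-1)$-cliques in vertex neighbourhoods. That step is a discrete counterpart of the argument in~\cite{KLPS}.

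\medskip
\noindent\textbf{Organisation.} Section~\ref{sec:prelim} collects properties of $h_r$, introduces sparse sets and derives Corollary~\ref{cor:structure} from Theorem~\ref{th:main}. We treat triangles in Section~\ref{sec:tri} and larger cliques in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

For a vertex set $Y$ of a graph, $K_s(Y)$ is the number of $s$-cliques in $Y$ and $e(Y):=K_2(Y)$. The neighbourhood of a vertex $v$ is $N(v)$, and two vertices are \emph{twins} if they have the same neighbourhood. The \emph{join} $G_1\vee G_2$ is the disjoint union of $G_1$ and $G_2$ together with all edges between them. We write $x^+:=\max\{x,0\}$.

A vector of non-negative integers is \emph{balanced} if its entries differ by at most $1$. We often use the identity
\begin{equation}\label{eq:merge}
\sigma_s(\bp,x,y)=\sigma_s(\bp,x+y)+xy\,\sigma_{s-2}(\bp).
\end{equation}
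It shows that the balanced vector maximises $\sigma_s$ among non-negative integer vectors of the same length and sum, and maximises $\sigma_2$ even if negative entries are allowed.

\subsection{Properties of $h_r$}

Let $s\ge3$. With $\ba$ as in~\eqref{eq:a}, the definition and~\eqref{eq:merge} give
\begin{equation}\label{eq:incr}
h_s(n,m)-h_s(n,m-1)=\sigma_{s-2}(a_1,\dots,a_{k-2}).
\end{equation}
So $h_s(n,\cdot)$ is non-decreasing, vanishes up to $t_{s-1}(n)$, and increases strictly afterwards. Also, if a non-negative integer vector $\mathbf x$ becomes balanced when a smallest entry is deleted, then
\begin{equation}\label{eq:full}
h_s(\sigma_1(\mathbf x),\sigma_2(\mathbf x))=\sigma_s(\mathbf x).
\end{equation}
The formula for $h_s$ remains a lower bound when the last part has negative size. A continuous version of this fact is used in~\cite{KLPS}.

\begin{lemma}\label{lem:formal}
Let $s\ge3$, $c\ge0$, $y$ and $d$ be integers. Let $\bp$ be a possibly empty vector with entries in $\{c,c+1\}$, and let $n:=\sigma_1(\bp,c,y)\ge0$. Suppose that {\rm(i)} $0\le d\le c+1-y$, or {\rm(ii)} $y\le0$ and $d\ge cy$. Then
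\[
h_s\big(n,\sigma_2(\bp,c,y)-d\big)\ge\sigma_s(\bp,c,y)-d\,\sigma_{s-2}(\bp).
\]
\end{lemma}

\begin{proof}
If (i) holds and $y\ge1$, we have equality. This is the definition of $h_s$ when $d\le c-y$, and it is~\eqref{eq:full} for $(\bp,c+1,y-1)$ when $d=c+1-y$. In all other cases (ii) holds. Put $x:=c+y\le c$ and $f:=d-cy\ge0$. By~\eqref{eq:merge} we have to show that
\[
h_s\big(n,\sigma_2(\bp,x)-f\big)\ge\sigma_s(\bp,x)-f\sigma_{s-2}(\bp).
\]
We use induction on the length $i$ of $\bp$. For $i=0$ the right-hand side is zero, so let $i\ge1$.

If $x<0$, write $\bp=(\bp',c')$ with $c'$ a smallest entry. Apply the induction hypothesis to $\bp',c',x,f$ and use $\sigma_{s-2}(\bp')\le\sigma_{s-2}(\bp)$.

If $x\ge0$, then~\eqref{eq:full} gives equality for $f=0$. So it suffices to bound the increment~\eqref{eq:incr} by $\sigma_{s-2}(\bp)$ for $1\le m\le\sigma_2(\bp,x)$. For such $m$ we have $k\le i+1$ and $a_{k-1}+a_k\ge a_1\ge n/(i+1)\ge x$. Hence $a_1+\dots+a_{k-2}\le\sigma_1(\bp)$, and the bound follows because $\bp$ is balanced.
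\end{proof}

\subsection{Sparse sets}

Fix an integer $q\ge1$ and an $(n,m)$-graph $G$ with vertex set $V$. For an integer $\lambda\ge0$, let $\bb_\lambda$ be the balanced vector of length $q$ and sum $\lambda$. Its smallest entry is $c_\lambda:=\lfloor\lambda/q\rfloor$. Define $\bb'_\lambda$ by
\[
\bb_\lambda=(\bb'_\lambda,c_\lambda),\qquad\text{so that}\qquad \bb_{\lambda+1}=(\bb'_\lambda,c_\lambda+1)
\]
up to the order of the entries. For $Y\subseteq V$ and $s\ge2$ put
\begin{align*}
\varphi_s^\lambda(Y)&:=\sigma_s(\bb_\lambda,|Y|-\lambda)-K_s(Y), & \pi^\lambda(Y)&:=\lambda+c_\lambda+1-|Y|,\\
\psi^\lambda(Y)&:=\varphi_2^\lambda(Y), & \rho^\lambda(Y)&:=(c_\lambda+1)\pi^\lambda(Y)-\psi^\lambda(Y),\\
D_s^\lambda(Y)&:=\varphi_s^\lambda(Y)-\sigma_{s-2}(\bb_\lambda)\,\psi^\lambda(Y).
\end{align*}
If the join of $T_q(\lambda)$ with a triangle-free graph has the same order and size as $G[Y]$, then it has $K_s(Y)+D_s^\lambda(Y)$ cliques of order $s$. So $D_s^\lambda$ measures a deficit of $s$-cliques.

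By~\eqref{eq:merge}, raising $\lambda$ has the following effect (with $s\ge3$ in the second identity):
\begin{equation}\label{eq:shift}
\varphi_s^{\lambda+1}=\varphi_s^\lambda-\sigma_{s-2}(\bb'_\lambda)\,\pi^\lambda,\qquad
D_s^{\lambda+1}=D_s^\lambda+\sigma_{s-3}(\bb'_\lambda)\,\rho^\lambda .
\end{equation}
If $s\ge3$, $v\notin Y$ and $N:=N(v)\cap Y$, then the definitions give
\begin{equation}\label{eq:add}
D_s^\lambda(Y\cup\{v\})=D_s^\lambda(Y)+\varphi_{s-1}^\lambda(N),\qquad
\rho^\lambda(Y\cup\{v\})=\rho^\lambda(Y)-\pi^\lambda(N).
\end{equation}
We also need
\[
R^\lambda(b):=b(n-\lambda-b)+\psi^\lambda(V)=\sigma_2(\bb_\lambda,b,n-\lambda-b)-m,
\]
which satisfies
\begin{equation}\label{eq:R}
R^\lambda(c_\lambda+1)=R^{\lambda+1}(c_\lambda)=-\rho^\lambda(V),\qquad
R^\lambda(c_\lambda)=(\lambda+2c_\lambda+1-n)-\rho^\lambda(V).
\end{equation}

\begin{lemma}\label{lem:sum}
Let $s\ge3$ and $\bb_\lambda=(b_1,\dots,b_q)$, and let $\bb^{(i)}$ be $\bb_\lambda$ with $b_i$ deleted. Then
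\[
\sum_{v\in V}\varphi_{s-1}^\lambda(N(v))=sD_s^\lambda(V)+\sum_{i=1}^q b_i\,\sigma_{s-3}(\bb^{(i)})\,R^\lambda(b_i).
\]
\end{lemma}

\begin{proof}
Write $\sigma_j:=\sigma_j(\bb_\lambda)$, $\ell:=n-\lambda$ and $\psi:=\psi^\lambda(V)$. The left-hand side is $n\sigma_{s-1}+(2m-n\lambda)\sigma_{s-2}-sK_s(G)$. Substituting $m=\sigma_2+\lambda\ell-\psi$ and $K_s(G)=\sigma_s+\ell\sigma_{s-1}-\psi\sigma_{s-2}-D_s^\lambda(V)$ turns it into
\[
sD_s^\lambda(V)+\psi\big[(s-2)\sigma_{s-2}\big]+\ell\big[\lambda\sigma_{s-2}-(s-1)\sigma_{s-1}\big]-\big[(\lambda^2-2\sigma_2)\sigma_{s-2}-\lambda\sigma_{s-1}+s\sigma_s\big].
\]
Since $b_i\sigma_{j-1}(\bb^{(i)})=\sigma_j-\sigma_j(\bb^{(i)})$ and $\sum_ib_i\sigma_{j-1}(\bb^{(i)})=j\sigma_j$, the three brackets equal $\sum_ib_i^t\sigma_{s-3}(\bb^{(i)})$ for $t=1,2,3$ respectively.
\end{proof}

\begin{definition}
A set $Y\subseteq V$ is \emph{$\lambda$-sparse} if $\psi^\lambda(Y)\ge0$. The \emph{level} of $G$ is the largest integer $\lambda$ for which $G$ has a $\lambda$-sparse set.
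\end{definition}

The level exists, as the empty set is $0$-sparse and $\psi^\lambda(Y)\to-\infty$ as $\lambda\to\infty$. A $\lambda$-sparse set $Y$ has $e(Y)\le t_{q+1}(|Y|)$. If the level of $G$ is at most $\lambda$, then~\eqref{eq:shift} gives
\begin{equation}\label{eq:level}
\psi^\lambda(Y)\le\pi^\lambda(Y)-1\qquad\text{for all }Y\subseteq V.
\end{equation}

\begin{lemma}\label{lem:subset}
Let $s\ge3$, let $G$ have level at most $\lambda$, and let $Y\subseteq V$ satisfy $K_s(Y)\ge h_s(|Y|,e(Y))$.
\begin{enumerate}[label={\rm(\alph*)}]
\item If $Y$ is $\lambda$-sparse, then $\varphi_s^\lambda(Y)\le\sigma_{s-2}(\bb'_\lambda)\psi^\lambda(Y)$. Equivalently, $D_s^\lambda(Y)\le-c_\lambda\sigma_{s-3}(\bb'_\lambda)\psi^\lambda(Y)$.
\item Suppose that $q\ge s-1$, $c_\lambda\ge1$ and $Y$ is not $\lambda$-sparse. Then $\varphi_s^\lambda(Y)<0$. If moreover $\pi^\lambda(Y)\le0$, then $\varphi_s^\lambda(Y)\le\sigma_{s-2}(\bb'_\lambda)(\pi^\lambda(Y)-1)$.
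\end{enumerate}
\end{lemma}

\begin{proof}
Put $y:=|Y|-\lambda$ and $c:=c_\lambda$. By~\eqref{eq:level}, part (a) is Lemma~\ref{lem:formal}(i) with $\bp=\bb'_\lambda$ and $d=\psi^\lambda(Y)$.

In (b) we have $\kappa:=\sigma_{s-2}(\bb'_\lambda)\ge1$ and $e(Y)>\sigma_2(\bb_\lambda,y)$. If $y<0$, then Lemma~\ref{lem:formal}(ii) with $d=-1$ gives $\varphi_s^\lambda(Y)\le-\kappa$. If $0\le y\le c$, then $\sigma_2(\bb_\lambda,y)\ge t_q(|Y|)\ge t_{s-1}(|Y|)$. So $\varphi_s^\lambda(Y)<0$ by~\eqref{eq:full} and the strict monotonicity of $h_s$.

Finally let $y>c$, that is, $\pi^\lambda(Y)\le0$. Take the least $\nu>\lambda$ with $\pi^\nu(Y)\ge0$. Then $c_{\nu-1}\le|Y|-\nu\le c_\nu+1$, so $(\bb_\nu,|Y|-\nu)$ is balanced. As $Y$ is not $\nu$-sparse, $e(Y)>t_{q+1}(|Y|)$. The increment~\eqref{eq:incr} at $t_{q+1}(|Y|)+1$ is $\sigma_{s-2}$ of the $q$ largest part sizes of $T_{q+1}(|Y|-1)$. This is at least $\kappa$ because $|Y|-1\ge\lambda+c$. Hence $\varphi_s^\nu(Y)\le-\kappa$. Since $\pi^i(Y)\le0$ for $\lambda\le i<\nu$, it follows from~\eqref{eq:shift} that $\varphi_s^\lambda(Y)\le\kappa\pi^\lambda(Y)-\kappa$.
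\end{proof}

Next we relate the deficits to $h_s$. For integers $y\le n$ let $M_n(y):=t_{q+1}(n-y)+y(n-y)$. By~\eqref{eq:merge},
\begin{equation}\label{eq:M}
M_n(y)-M_n(y-1)=\Big\lfloor\frac{n-y}{q+1}\Big\rfloor+1-y.
\end{equation}

\begin{lemma}\label{lem:lines}
Let $k,\ba,d$ be as in~\eqref{eq:a}, suppose that $k=q+2$, and put $\lambda_0:=a_2+\dots+a_{k-1}$. Let $3\le s\le k$ and $\nu\ge\lambda_0$. Then:
\begin{enumerate}[label={\rm(\alph*)}]
\item $c_\nu\ge1$ and $n\le\nu+2c_\nu+1$;
\item $D_s^\nu(V)\ge h_s(n,m)-K_s(G)$, and whether equality holds does not depend on $s$;
\item if $K_s(G)\le h_s(n,m)$, then $\sum_{v\in V}\varphi_{s-1}^{\lambda_0}(N(v))\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because $c_{\lambda_0}=a_{k-1}$ and $n=\lambda_0+a_1+a_k$.

We have $R^{\lambda_0}(b)=(a_1-b)(b-a_k)+d$. Let $\lambda_1:=a_1+\dots+a_{k-2}\in\{\lambda_0,\lambda_0+1\}$. By~\eqref{eq:merge}, $D_s^{\lambda_1}(V)=h_s(n,m)-K_s(G)$. If $\lambda_1>\lambda_0$, then $a_1=c_{\lambda_0}+1$, so $\rho^{\lambda_0}(V)=-d\le0$ by~\eqref{eq:R}. For $i\ge\lambda_1$ we have $n-i-c_i-1\le a_k-1$, so~\eqref{eq:R} and~\eqref{eq:M} give
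\[
\rho^i(V)=m-M_n(n-i-c_i-1)\ge m-M_n(a_k-1)>0.
\]
Thus, by~\eqref{eq:shift}, $D_s^\nu(V)-D_s^{\lambda_1}(V)$ is the sum of $\sigma_{s-3}(\bb'_i)\,|\rho^i(V)|$ over $\min\{\nu,\lambda_1\}\le i<\max\{\nu,\lambda_1\}$. The coefficients $\sigma_{s-3}(\bb'_i)$ are positive, which proves (b). Since $R^{\lambda_0}(b)\ge0$ for $a_k\le b\le a_1$, part (c) follows from (b) and Lemma~\ref{lem:sum}.
\end{proof}

\subsection{Exact structure from triangle minimisers}

\begin{proof}[Proof of Corollary~\ref{cor:structure}]
Let $\cH_0(n,m)$ consist of the $(n,m)$-graphs obtained from a complete $(k-1)$-partite graph by inserting a possibly empty triangle-free graph into each part. We use two published results.
\begin{itemize}
\item By the main theorem of~\cite{LPS}, if $n\ge n_0(\eps)$ and $t_2(n)<m\le\binom n2-\eps n^2$, then every $(n,m)$-graph with the fewest triangles lies in $\cH_0(n,m)\cup\cH_2^*(n,m)$.
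\item By~\cite[Theorem~1.1, Propositions~1.2 and~3.1]{LP}, if $r\ge4$ and $m>t_{r-1}(n)$, then every member of $\cH_1^*(n,m)\cup\cH_2^*(n,m)$ has $h_r(n,m)$ cliques of order $r$, and the minimisers of $K_r$ within $\cH_0(n,m)$ are exactly the members of $\cH_1^*(n,m)$.
\end{itemize}
By Theorem~\ref{th:main}, the minimum number of $r$-cliques is $h_r(n,m)$ and every minimiser has the fewest triangles. The corollary follows.
\end{proof}

\section{Proof for triangles}\label{sec:tri}

\begin{proposition}\label{pr:tri}
Let $q\ge1$, and let $G$ be a graph of level $\lambda$ on a set $V$ of $n\le\lambda+2c_\lambda+1$ vertices. Then $\min\{D_3^\lambda(V),D_3^{\lambda+1}(V)\}\le0$.
\end{proposition}

For a given $q$, this implies that $K_3(G)\ge h_3(n,m)$ whenever $t_{q+1}(n)<m\le t_{q+2}(n)$. Indeed, suppose that $K_3(G)<h_3(n,m)$. By Lemma~\ref{lem:lines}(c), some neighbourhood is $\lambda_0$-sparse, so the level is at least $\lambda_0$. Parts (a) and (b) of that lemma now contradict the proposition.

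We prove the proposition by induction on $q$. We may therefore assume that $K_3\ge h_3$ for all graphs with $m\le t_{q+1}(n)$, which is trivial for $q=1$. In particular, Lemma~\ref{lem:subset}(a) with $s=3$ applies to every sparse set.

Write $D^\nu:=D_3^\nu$. We first show that every counterexample satisfies
\begin{equation}\label{eq:higher}
D^{\nu+1}(V)\ge D^\nu(V)+1\qquad\text{for all }\nu>\lambda.
\end{equation}
Otherwise take the least $\nu>\lambda$ with $\rho^\nu(V)\le0$. Then $D^\nu(V)>0$, and $R^\nu(c_\nu)$ and $R^\nu(c_\nu+1)$ are non-negative by~\eqref{eq:R}. So Lemma~\ref{lem:sum} yields a $\nu$-sparse neighbourhood, which is impossible.

Choose a counterexample $G$ by the following criteria, in this order:
\begin{enumerate}[label={\rm(G\arabic*)}]
\item $n$ is minimum;
\item $\lambda$ is maximum;
\item $D^\lambda(V)+D^{\lambda+1}(V)$ is maximum;
\item the number of pairs of twins is maximum.
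\end{enumerate}
For the rest of this section, \emph{sparse} means $\lambda$-sparse and $\psi:=\psi^\lambda$. Put
\[
c:=c_\lambda,\quad a:=n-\lambda-c-1,\quad D_0:=D^\lambda(V)\ge1,\quad D_1:=D^{\lambda+1}(V)\ge1,\quad \rho:=\rho^\lambda(V)=D_1-D_0 .
\]
For $v\in V$ let $X_v:=V\setminus N(v)$, so that $v\in X_v$, and let
\[
x_v:=|X_v|,\qquad \psi_v:=\psi(N(v)),\qquad \pi_v:=\pi^\lambda(N(v))=x_v-a .
\]
Let $S$ be the set of vertices with sparse neighbourhoods.

\subsection{Symmetrisation}

\begin{claim}\label{cl:S}
The set $S$ is non-empty. Every $v\in S$ has $X_v\subseteq S$ and $D_0\le\psi_v<\pi_v$. In particular, $\psi_v+\rho\ge1$.
\end{claim}

\begin{proof}
Let $Y$ be any sparse set. By Lemma~\ref{lem:subset}(a), $D^\lambda(Y)\le0$, so $Y\ne V$. For $u\notin Y$ the graph $G-u$ has level $\lambda$, and $D^{\lambda+1}(V\setminus\{u\})=D_1-\psi^{\lambda+1}(N(u))>0$. By (G1), $0\ge D^\lambda(V\setminus\{u\})=D_0-\psi_u$. Thus $S\ne\emptyset$. The other assertions follow by taking $Y=N(v)$ and using~\eqref{eq:level}.
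\end{proof}

For an edge $uv$ define
\[
w(uv):=\lambda-|N(u)\cap N(v)|=|X_u\cup X_v|-(c+a+1).
\]
Parts (i) and (ii) below are codegree conditions of the kind used for worst counterexamples in~\cite{LPS}.

\begin{claim}\label{cl:sym}
\begin{enumerate}[label={\rm(\roman*)}]
\item Every edge $uv$ has $w(uv)\ge0$.
\item If $u,v\in S$ are distinct and non-adjacent, then $|X_u\cup X_v|\le c+a$.
\item If $u,v\in S$ are non-adjacent, are not twins, and $x_u\ge x_v$, then $x_u\ge x_v+2$, $\psi_u>\psi_v$ and $X_v\not\subseteq X_u$.
\end{enumerate}
\end{claim}

\begin{proof}
Suppose that we change the neighbourhood of one vertex from $N$ to $N'$, and that the new graph still has a sparse set. Put $\alpha:=\psi(N')-\psi(N)$ and $\beta:=|N'|-|N|$. By~\eqref{eq:add}, $D^\nu(V)$ increases by $\alpha+(\nu-\lambda)\beta$. We cannot have
\begin{equation}\label{eq:forbidden}
\alpha,\beta\ge0\text{ and }\alpha+\beta>0,\qquad\text{or}\qquad \alpha\ge1\text{ and }\beta=-1.
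\end{equation}
Indeed, by~\eqref{eq:higher}, all $D^\nu(V)$ with $\nu\ge\lambda$ would stay positive. The new graph would then be a counterexample, and it would violate (G2) or (G3).

Deleting an edge $uv$ preserves sparse sets and has $\alpha=-w(uv)$, $\beta=-1$. This gives (i). In (ii), adding $u$ to $N(v)$ has $\beta=1$ and $\alpha=|X_u\cup X_v|-(c+a+1)$. If $\alpha\ge0$, then the new neighbourhood of $v$ is sparse and~\eqref{eq:forbidden} holds. So $\alpha<0$.

In (iii) we may replace $N(u)$ by $N(v)$, which stays sparse. Here $\alpha=\psi_v-\psi_u$ and $\beta=x_u-x_v$. We may also replace $N(v)$ by $N(u)$, which reverses both signs. If $x_u=x_v$, then~\eqref{eq:forbidden} forces $\psi_u=\psi_v$, so neither replacement changes any $D^\nu(V)$. The one that moves a vertex into the larger of the two twin classes (either one if they are equally large) violates (G4). Hence $x_u>x_v$. The first replacement now gives $\psi_u>\psi_v$, and the second gives $x_u\ne x_v+1$. Finally, if $X_v\subseteq X_u$, take $y\in X_u\setminus X_v$. Then $vy$ is an edge and $X_v\cup X_y\subseteq X_u\cup X_y$, contrary to (i) and (ii).
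\end{proof}

\subsection{Sums over non-neighbourhoods}

For $v\in S$ define
\[
C_v:=K_3(X_v)+\sum_{uu'\in E(G[X_v])}w(uu'),\qquad \delta_v:=\pi_v-\psi_v-e(X_v).
\]
The count behind~\eqref{eq:psi} below is a one-vertex form of the double counting in~\cite{Ra,Re}.

\begin{claim}\label{cl:sums}
For every $v\in S$ and every independent set $I\subseteq X_v$,
\begin{align}
\sum_{u\in X_v}\psi_u&\ge c\psi_v+C_v+D_0,\label{eq:psi}\\
\sum_{u\in X_v}\pi_u&=c\pi_v+\delta_v-\rho,\label{eq:pi}\\
C_v&\ge\max\Big\{\sum_{u\in I}(\psi_u-\psi_v)^+,\ \frac13\sum_{u\in X_v}(\psi_u-\psi_v)\Big\}.\label{eq:C}
\end{align}
\end{claim}

\begin{proof}
Let $X:=X_v$ and $\theta:=\sigma_2(\bb_\lambda)-\lambda^2$. Then $\psi(Y)=\theta+\lambda|Y|-e(Y)$, and $D^\lambda(Y)$ equals $\theta|Y|+\lambda e(Y)-K_3(Y)$ plus a constant. Let $T_j$ be the number of triangles with exactly $j$ vertices in $X$. Counting the edges and triangles that meet $X$, we get
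\[
\sum_{u\in X}\psi_u-\big(D_0-D^\lambda(N(v))\big)=\lambda e(X)-T_2-2T_3=C_v .
\]
Since $D^\lambda(N(v))\le-c\psi_v$ by Lemma~\ref{lem:subset}(a), this proves~\eqref{eq:psi}.

Adding the vertices of $X$ to $N(v)$ one at a time, we obtain from~\eqref{eq:add} that $\rho^\lambda(N(v))-\rho=\sum_{u\in X}\pi_u+e(X)$. This is~\eqref{eq:pi}.

For $u\in X$ let
\[
g_u:=\psi_u-\psi(N(u)\cap N(v))=e(N(u)\cap X)+\sum_{u'\in N(u)\cap X}w(uu')\ \ge\ 0.
\]
Exchanging $u$ and $v$ gives $\psi_v\ge\psi(N(u)\cap N(v))$, so $g_u\ge(\psi_u-\psi_v)^+$. An edge or triangle has at most one vertex in $I$, and at most three in all. Hence $\sum_{u\in I}g_u\le C_v$ and $\sum_{u\in X}g_u\le3C_v$, which proves~\eqref{eq:C}.
\end{proof}

At a vertex maximising $\psi_v/\pi_v$, the relations~\eqref{eq:psi} and~\eqref{eq:pi} are incompatible unless $\delta_v>0$. We shall see that the vertices which obstruct this argument have many twins. Let $Z$ be the set of $v\in S$ such that
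\[
x_v\in\{c,c+1\}\text{ and }\delta_v>0,\qquad\text{or}\qquad x_v=c-1\text{ and }\delta_v>\pi_v/2 .
\]
Let $P_v$ be the twin class of $v$, including $v$, and $p_v:=|P_v|$. Note that $Z$ is a union of twin classes.

\begin{claim}\label{cl:Z}
We have $a\ge1$ and $S\ne Z$. Moreover, every $v\in S$ has the following properties:
\begin{enumerate}[label={\rm(\roman*)}]
\item if $x_v\ge c+2$, then $\delta_v<0$;
\item $p_v>2\delta_v-\pi_v$;
\item if $v\in Z$, then $p_v\ge a+2+\psi_v-D_0$, and if also $x_v=c+1$, then $4p_v>\pi_v$;
\item $Z\cap X_v$ is independent.
\end{enumerate}
\end{claim}

\begin{proof}
First, every $v\in S$ has $e(X_v)\ge1$. Otherwise $X_v\subseteq X_u$ for all $u\in X_v$, so $X_v=P_v$ by Claim~\ref{cl:sym}(iii). Then~\eqref{eq:psi} gives $x_v>c$, while~\eqref{eq:pi} and $\psi_v+\rho\ge1$ give $x_v<c+1$.

By~\eqref{eq:psi}, a vertex $v\in S$ with the largest $\psi_v$ has $x_v\ge c+1$. So $a\ge1$ by Claim~\ref{cl:sym}(ii).

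Now let $v\in S$ be arbitrary and $Q:=X_v\setminus P_v$. For $u\in Q$ put $i_u:=|X_v\setminus X_u|$ and $o_u:=|X_u\setminus X_v|$. By Claim~\ref{cl:sym}(iii) these numbers are positive and differ by at least $2$, so $i_u+o_u\ge4$. As $i_u$ is the degree of $u$ in $G[X_v]$ and $o_u-i_u=\pi_u-\pi_v$, we have
\[
\sum_{u\in Q}i_u=2(\pi_v-\psi_v-\delta_v),\qquad \sum_{u\in Q}(o_u-i_u)=(c-x_v)\pi_v+\delta_v-\rho .
\]
Adding these gives $0\le(c+2-x_v)\pi_v-\delta_v-2\psi_v-\rho$, which implies (i). Since $p_v=a+\pi_v-|Q|$, the bounds $|Q|\le\sum i_u$ and $4|Q|\le\sum(i_u+o_u)$ give
\begin{align}
p_v&\ge a+2\psi_v+2\delta_v-\pi_v,\label{eq:p1}\\
4p_v&\ge4a+(x_v-c)\pi_v+4\psi_v+\rho+3\delta_v.\label{eq:p2}
\end{align}
Inequality~\eqref{eq:p1} gives (ii), and also (iii) when $x_v=c-1$. The rest of (iii) follows from~\eqref{eq:p2}, because $\delta_v\ge1$ and $4\psi_v+\rho=4(\psi_v-D_0)+3D_0+D_1\ge4(\psi_v-D_0)+4$.

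If $u,u'\in Z\cap X_v$ are adjacent, then $P_{u'}\subseteq X_v\setminus X_u$. So $|X_u\cup X_v|\ge(c-1)+(a+2)$, contrary to Claim~\ref{cl:sym}(ii). This proves (iv). Finally, $X_v\subseteq S$ spans an edge, so (iv) shows that $S\ne Z$.
\end{proof}

\subsection{The maximum principle}

Choose $v\in S\setminus Z$ maximising $\tau:=\psi_v/\pi_v\in(0,1)$. For $u\in S$ put $\eta_u:=\psi_u-\tau\pi_u$. Thus $\eta_v=0$, and $\eta_u\le0$ for $u\in S\setminus Z$. Let
\[
\gamma:=D_0+\tau\rho=(1-\tau)D_0+\tau D_1>0 .
\]
Subtracting $\tau$ times~\eqref{eq:pi} from~\eqref{eq:psi}, we get
\begin{equation}\label{eq:eta}
\tau\delta_u+\sum_{u'\in Z\cap X_u}\eta_{u'}\ \ge\ c\eta_u+C_u+\gamma\qquad\text{for all }u\in S.
\end{equation}

Let $I:=Z\cap X_v$. This set is independent and contains no twin of $v$. Apply~\eqref{eq:eta} at $v$, use the first bound in~\eqref{eq:C}, and note that $\eta_u=\psi_u-\psi_v-\tau(x_u-x_v)$. This gives
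\begin{equation}\label{eq:A}
\tau\delta_v\ \ge\ \gamma+\sum_{u\in I}\big((\psi_v-\psi_u)^++\tau(x_u-x_v)\big).
\end{equation}
Next let $\Sigma:=\sum_{u\in X_v}(\psi_u-\psi_v)$. By~\eqref{eq:psi} and the second bound in~\eqref{eq:C}, we have $\Sigma\ge\frac32((c-x_v)\psi_v+D_0)$. By~\eqref{eq:pi}, we have $\Sigma\le\sum_{u\in I}\eta_u+\tau((c-x_v)\pi_v+\delta_v-\rho)$. Hence
\begin{equation}\label{eq:B}
\tau\delta_v+\sum_{u\in I}\eta_u\ >\ \tfrac12(c-x_v)\tau\pi_v .
\end{equation}

\medskip\noindent\emph{Case 1: some $u\in I$ has $x_u<x_v$.}
Then $P_u\subseteq I$ and $\psi_v-\psi_u\ge1$. By Claim~\ref{cl:Z}(iii),
\[
\sum_{u'\in I}(\psi_v-\psi_{u'})^+\ge(\psi_u-D_0+1)(\psi_v-\psi_u)\ge\psi_v-D_0 .
\]
Also, $x_v-x_{u'}$ is at most the degree of $u'$ in $G[X_v]$, so $\sum_{u'\in I}(x_{u'}-x_v)\ge-e(X_v)$. Now~\eqref{eq:A} gives $\tau(\pi_v-\psi_v)\ge\psi_v+\tau\rho$. As $\tau\pi_v=\psi_v$, this says that $\psi_v+\rho\le0$, contrary to Claim~\ref{cl:S}.

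\medskip\noindent\emph{Case 2: no $u\in I$ has $x_u<x_v$.}
By Claim~\ref{cl:sym}(iii), every $u\in I$ satisfies $x_u\ge x_v+2$ and has a neighbour in $X_v$. Thus $e(X_v)\ge|I|$, and~\eqref{eq:A} gives
\begin{equation}\label{eq:case2}
\delta_v>\sum_{u\in I}(x_u-x_v)\ge0,\qquad \pi_v>\delta_v+e(X_v)>\sum_{u\in I}(x_u-x_v+1).
\end{equation}
Since $v\notin Z$, Claim~\ref{cl:Z}(i) leaves two possibilities:
\begin{equation}\label{eq:two}
x_v=c-1\text{ and }\delta_v\le\pi_v/2,\qquad\text{or}\qquad x_v\le c-2 .
\end{equation}
In both, $\delta_v\le\frac12(c-x_v)\pi_v$, so $I\ne\emptyset$ by~\eqref{eq:B}.

Suppose that some $u\in I$ has $x_u=c+1$. Then $4p_u>\pi_u>\pi_v$. By~\eqref{eq:case2}, the first possibility in~\eqref{eq:two} gives $\pi_v/2\ge\delta_v>2p_u$, and the second gives $\pi_v>4p_u$. Both are contradictions.

Hence $x_u\in\{c-1,c\}$ for all $u\in I$, and so $x_v\le c-2$. By Claim~\ref{cl:sym}(iii), $I$ is a single twin class $P_u$. From~\eqref{eq:case2} we get
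\begin{equation}\label{eq:small}
3p_u<\pi_v<c .
\end{equation}
From~\eqref{eq:B} we get $p_u\eta_u>\tau(\pi_v-\delta_v)>\tau e(X_v)\ge\tau p_u$, so $\eta_u>\tau$.

Finally we apply~\eqref{eq:eta} at $u$. Let $J:=(Z\cap X_u)\setminus P_u$. This set is independent, and every $u'\in J$ has $x_{u'}=x_u+2$ by Claim~\ref{cl:sym}(iii). So~\eqref{eq:C} gives $C_u\ge\sum_{u'\in J}(\eta_{u'}-\eta_u+2\tau)$. Since $p_u+|J|\le x_u\le c$, we obtain
\[
\tau\delta_u>(c-p_u-|J|)\eta_u+2\tau|J|\ge\tau(c-p_u).
\]
By Claim~\ref{cl:Z}(ii), $p_u>2\delta_u-\pi_u>2(c-p_u)-c$. Thus $3p_u>c$, contrary to~\eqref{eq:small}.

\medskip
This proves Proposition~\ref{pr:tri}, and with it Theorem~\ref{th:main} for $r=3$.

\section{Proof of the main result}\label{sec:main}

We use induction on $n$, for all $r$ simultaneously. Let $r\ge4$. If $m\le t_{r-1}(n)$, then $h_r(n,m)=0$ and there is nothing to prove. So let $G$ be an $(n,m)$-graph with
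\[
m>t_{r-1}(n)\qquad\text{and}\qquad K_r(G)\le h_r(n,m).
\]
We have to show that $K_r(G)=h_r(n,m)$ and $K_3(G)=h_3(n,m)$.

\subsection{Joins}

Here we treat the case when the complement of $G$ is disconnected. The two operations that we use, rearranging three parts and shifting edges between two parts, also appear in~\cite{LP}.

\begin{claim}\label{cl:H}
Every $(n,m)$-graph $F\in\cH$ satisfies $K_r(F)-h_r(n,m)\ge K_3(F)-h_3(n,m)$.
\end{claim}

\begin{proof}
We use induction on $K_3(F)$. Write $F$ as the join of a triangle-free graph $B$ with a complete partite graph whose vector of part sizes is $\bp$. By merging two parts if necessary, we may assume that $B$ has an edge. As $F$ contains an $r$-clique, $\bp$ has at least $r-2$ entries. Since $e(B)\le|V(B)|^2/4$, there are reals $\xi\ge\xi'>0$ with $\xi+\xi'=|V(B)|$ and $\xi\xi'=e(B)$. If they are integers, we may assume that $B$ is complete bipartite, as this changes no clique count.

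Take a part $A$ outside $B$. The graph induced on $A\cup V(B)$ has no $4$-clique, so the graph $H^*$ of the same order and size has at most three parts. Replace the former by the latter. The result lies in $\cH$. The number of triangles falls by some $\Delta$, where $\Delta\ge0$ by Section~\ref{sec:tri}. The number of $r$-cliques falls by $\Delta$ times the number of $(r-3)$-cliques in the other parts, hence by at least $\Delta$. If $\Delta>0$, we are done by induction.

So assume that $\Delta=0$ for every choice of $A$ and $B$. Comparing the polynomials $\sum_sK_sz^s$ of the two graphs, we get
\[
(1+|A|z)(1+\xi z)(1+\xi'z)=(1+a'_1z)\big(1+(a'_2+a'_3)z+(a'_2a'_3-d')z^2\big),
\]
where $a'_1,a'_2,a'_3,d'$ are the parameters~\eqref{eq:a} of this $H^*$. The last factor is $(1+\zeta z)(1+\zeta'z)$ with $a'_2\le\zeta<a'_2+1$ and $\zeta'\le\zeta$, and $\zeta$ is an integer only if $d'=0$.

If $\xi$ is not an integer, then $|A|=a'_1$ and $\xi=\zeta$. So $a'_2,a'_3,d'$ do not depend on $A$, and all entries of $\bp$ lie in $\{a'_2,a'_2+1\}$. Hence $(\bp,a'_2,a'_3)$ and $d'$ satisfy~\eqref{eq:a}. If $\xi$ is an integer, then $F$ is complete partite and any two parts can serve as $B$. So the two largest of any three parts differ in size by at most $1$, and the part sizes satisfy~\eqref{eq:a} with $d=0$. In both cases $K_s(F)=h_s(n,m)$ for all $s\ge3$.
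\end{proof}

Suppose that $G=G_1\vee G_2$, with both vertex sets non-empty. Let $F_i$ be the graph $H^*$ of the same order and size as $G_i$, and let $F:=F_1\vee F_2$. By induction, $K_s(G_i)\ge K_s(F_i)$ for all $s$. So
\begin{equation}\label{eq:join}
K_r(G)=\sum_{s=0}^rK_s(G_1)K_{r-s}(G_2)\ge\sum_{s=0}^rK_s(F_1)K_{r-s}(F_2)=K_r(F).
\end{equation}

Each $F_i$ is the join of a bipartite graph $B_i$ with a complete partite graph, possibly on no vertices. Replace $B_1$ and $B_2$ by bipartite graphs on the same vertex sets with $e(B_1)+j$ and $e(B_2)-j$ edges. The admissible integers $j$ form an interval containing $0$. At each end of it, one of the two graphs is edgeless or complete bipartite, so the whole graph lies in $\cH$. The number of triangles is an affine function of $j$, and the number of $r$-cliques is a concave function of $j$. Hence the inequality of Claim~\ref{cl:H} holds at $j=0$ too, and
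\[
0\ge K_r(G)-h_r(n,m)\ge K_r(F)-h_r(n,m)\ge K_3(F)-h_3(n,m)\ge0 .
\]
Thus equality holds throughout, and also in~\eqref{eq:join}.

It remains to check that $K_3(G_i)=K_3(F_i)$, and by symmetry we may take $i=1$. Let $k_i$ be the number of parts of $F_i$, which is also its clique number. Then $k_1+k_2\ge r$. For $s:=\max\{3,\min\{k_1,r\}\}$ we have $K_{r-s}(F_2)>0$, so equality in~\eqref{eq:join} gives $K_s(G_1)=K_s(F_1)$. If $s=3$, we are done. Otherwise $s\le k_1$, so $G_1$ has more than $t_{s-1}(|V(G_1)|)$ edges, and the induction hypothesis gives $K_3(G_1)=K_3(F_1)$.

\subsection{All neighbourhoods are sparse}

From now on the complement of $G$ is connected. Let $V:=V(G)$, let $k\ge r$ be as in~\eqref{eq:a}, put $q:=k-2$, and let $\lambda$ be the level of $G$. By induction, every proper subset $Y$ of $V$ has $K_s(Y)\ge h_s(|Y|,e(Y))$ for all $s\ge3$, so Lemma~\ref{lem:subset} applies to it.

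We have $\lambda\ge\lambda_0$. Otherwise Lemma~\ref{lem:subset}(b) would give $\varphi_{r-1}^{\lambda_0}(N(v))<0$ for all $v$, contrary to Lemma~\ref{lem:lines}(c). Put $c:=c_\lambda\ge1$ and $\kappa:=\sigma_{r-3}(\bb'_\lambda)\ge1$. As before, \emph{sparse} means $\lambda$-sparse, and we omit the superscript $\lambda$ from $\psi$, $\pi$ and $\rho$.

\begin{claim}\label{cl:spread}
If a vertex $z$ lies outside some sparse set, then $N(z)$ is sparse.
\end{claim}

\begin{proof}
Suppose not, and let $W:=V\setminus\{z\}$. The set $N(z)$ is not $\nu$-sparse for any $\nu\ge\lambda$. So~\eqref{eq:add}, Lemma~\ref{lem:subset}(b) and Lemma~\ref{lem:lines}(b) give
\begin{equation}\label{eq:W}
D_r^\nu(W)>D_r^\nu(V)\ge0\qquad\text{for all }\nu\ge\lambda.
\end{equation}

By assumption $W$ has a sparse subset. Let $\tau\ge0$ be least such that $\psi(Y)\le\tau(\pi(Y)-1)$ for all sparse $Y\subseteq W$. By~\eqref{eq:level}, $\tau$ exists and $\tau\le1$. Fix a sparse $Y\subseteq W$ that attains equality. We claim that
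\begin{equation}\label{eq:tau}
\varphi_{r-1}^\lambda(N)\le\kappa\tau(\pi(N)-1)\qquad\text{for all }N\subseteq W.
\end{equation}
For sparse $N$ this follows from Lemma~\ref{lem:subset}(a). For other $N$ it follows from the first assertion of Lemma~\ref{lem:subset}(b) if $\pi(N)\ge1$, and from the second if $\pi(N)\le0$.

Consider the set function $\mu:=\psi-c(\pi-1)=c+\pi-\rho$. By~\eqref{eq:add}, if a vertex is added to a set in which its neighbourhood is $N$, then $\mu$ increases by $\pi(N)-1$. Add the vertices of $W\setminus Y$ to $Y$ one at a time. By~\eqref{eq:add}, \eqref{eq:tau} and Lemma~\ref{lem:subset}(a) with $s=r$,
\[
0<D_r^\lambda(W)\le-c\kappa\psi(Y)+\kappa\tau\big(\mu(W)-\mu(Y)\big)=\kappa\tau\big(\mu(W)-\psi(Y)\big).
\]
Hence $\mu(W)>0$. By~\eqref{eq:merge}, this means that $e(W)<M_{n-1}(y_0)$, where $y_0:=n-1-\lambda-c$.

Since $M_{n-1}(y)\to-\infty$ as $y\to-\infty$, there is $y\le y_0$ with $M_{n-1}(y-1)\le e(W)\le M_{n-1}(y)$. Write the balanced vector of length $q+1$ and sum $n-1-y$ as $(\bb_\nu,c')$, with $c'$ a smallest entry. Then $\nu\ge\lambda$, as $y\le y_0$. By~\eqref{eq:M}, the number $d':=M_{n-1}(y)-e(W)$ satisfies $0\le d'\le c'+1-y$. The induction hypothesis and Lemma~\ref{lem:formal}(i) now give
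\[
K_r(W)\ge h_r(n-1,e(W))\ge\sigma_r(\bb_\nu,c',y)-d'\sigma_{r-2}(\bb_\nu)=K_r(W)+D_r^\nu(W),
\]
where the last equality uses~\eqref{eq:merge} and $\psi^\nu(W)=d'-c'y$. This contradicts~\eqref{eq:W}.
\end{proof}

The set $V$ is not sparse, since $m>t_{q+1}(n)$. So Claim~\ref{cl:spread} yields a vertex with a sparse neighbourhood, and shows that this property passes from a vertex to all its non-neighbours. As the complement of $G$ is connected, every neighbourhood is sparse.

\subsection{Putting everything together}

Let $\nu:=\lambda$ if $\rho(V)\ge0$, and $\nu:=\lambda+1$ otherwise. By~\eqref{eq:shift}, $D_3^\nu(V)$ is the smaller of $D_3^\lambda(V)$ and $D_3^{\lambda+1}(V)$. So Proposition~\ref{pr:tri} and Lemma~\ref{lem:lines} give
\begin{equation}\label{eq:signs}
D_3^\nu(V)\le0\le D_r^\nu(V).
\end{equation}

By Lemma~\ref{lem:subset}(a), every vertex $v$ has $\varphi_{r-1}^\lambda(N(v))-\kappa\psi^\lambda(N(v))\le0$. By~\eqref{eq:shift}, this expression is unchanged when the superscripts are raised to $\lambda+1$. Sum it over $v$ and apply Lemma~\ref{lem:sum} at $\nu$, with $s=r$ and with $s=3$. Writing $\bb_\nu=(b_1,\dots,b_q)$, we get
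\begin{equation}\label{eq:final}
0\ \ge\ rD_r^\nu(V)-3\kappa D_3^\nu(V)+\sum_{i=1}^qb_i\big(\sigma_{r-3}(\bb^{(i)})-\kappa\big)R^\nu(b_i).
\end{equation}
Every term of the last sum is non-negative, by~\eqref{eq:R}:
\begin{itemize}
\item Let $\nu=\lambda$. The terms with $b_i=c$ vanish. Those with $b_i=c+1$ have $\sigma_{r-3}(\bb^{(i)})\le\kappa$ and $R^\nu(b_i)=-\rho(V)\le0$.
\item Let $\nu=\lambda+1$. The terms with $b_i=c+1$ vanish. Those with $b_i=c$ have $\sigma_{r-3}(\bb^{(i)})\ge\kappa$ and $R^\nu(b_i)=-\rho(V)>0$.
\end{itemize}
Now~\eqref{eq:signs} and~\eqref{eq:final} force $D_r^\nu(V)=D_3^\nu(V)=0$. By Lemma~\ref{lem:lines}(b),
\[
0=D_r^\nu(V)\ge h_r(n,m)-K_r(G)\ge0 ,
\]
so $K_r(G)=h_r(n,m)$. Equality thus holds in Lemma~\ref{lem:lines}(b) for $s=r$, and hence also for $s=3$. This gives $h_3(n,m)-K_3(G)=D_3^\nu(V)=0$, and Theorem~\ref{th:main} is proved. \qed

\end{document}
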